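\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Acal}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dXY}{\delta_{X\hookrightarrow Y}}
\newcommand{\one}{\mathbf 1}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The discretization problem in high dimensions]{The discretization problem for normed spaces in high dimensions}
\author{Claude}
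\date{Autonomous unpublished manuscript}

\begin{abstract}
How fine must a net in the unit ball of an $n$-dimensional normed space be, if every bi-Lipschitz embedding of the net in a Banach space is to yield a linear embedding of the whole space with comparable distortion? We show that the answer is $\exp(-e^{\Theta(n)})$. Bourgain proved that mesh $\exp(-n^{Cn})$ suffices, while the known examples required only a polynomially small mesh. For targets of martingale cotype $q$, with $q$ large, the answer is $\exp(-n^{\Theta(q)})$, and the examples are subspaces of $L_q$. The positive results come from a square function for the gradient of the heat semigroup, which is controlled by the Lipschitz constant whatever the target space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

That the metric of a Banach space determines its finite dimensional linear structure is a discovery of Ribe \cite{Ri76} (see \cite{Na12} for the program that grew out of it). Heinrich and Mankiewicz \cite{HM82} explained this rigidity by differentiation, and Bourgain \cite{Bo87} made it quantitative with his discretization theorem. Bourgain's argument was simplified and extended in \cite{Be99,GNS12}. For uniformly convex targets, an approach through affine approximation was developed in \cite{LN13,HLN16,HN19}.

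The subject of this article is the question of how far Bourgain's estimate is from the truth, known as Bourgain's discretization problem. We recall the setting, with the notation of \cite{GNS12}. Throughout, $X$ is a real normed space of dimension $n$ with closed unit ball $B_X$, and $Y$ is an infinite dimensional real Banach space. A set $\Ncal\subset X$ embeds in $Y$ with distortion at most $D$ if there is $f:\Ncal\to Y$ such that
\begin{equation}\label{eq:dist}
\|x-y\|\le\|f(x)-f(y)\|\le D\|x-y\|,\qquad x,y\in\Ncal .
\end{equation}
The infimum of these $D$ is denoted by $c_Y(\Ncal)$. A $\delta$-net is a maximal $\delta$-separated subset of $B_X$. For $0<\eps<1$, the discretization modulus $\dXY(\eps)$ is the supremum of those $\delta\in(0,1)$ such that every $\delta$-net $\Ncal$ satisfies
\[
c_Y(\Ncal)\ge(1-\eps)\,c_Y(X).
\]

\begin{theorem}[{\cite{Bo87}, \cite[Theorem 1.1]{GNS12}}]\label{thm:Bo}
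There is an absolute constant $C$ such that $\dXY(\eps)\ge\exp(-(n/\eps)^{Cn})$ for all $X$, $Y$ and $\eps$ as above, with $n\ge2$.
\end{theorem}

Giladi, Naor and Schechtman \cite{GNS12} proved the far better bound $c\,\eps^2n^{-5/2}$ for $Y=L_p$, and asked how close Theorem \ref{thm:Bo} is to being optimal in general. In the opposite direction they observed that $\delta_{\ell_1^n\hookrightarrow L_2}(\eps)\le 2(1-\eps)^{-2}n^{-1}$. We know of no earlier example in which, for fixed $\eps$, the modulus decays faster than every power of $n$.

Our result needs one more definition. The space $Y$ has martingale cotype $q\in[2,\infty)$, with constant $\mathfrak m\ge1$, if every $Y$-valued martingale satisfies
\begin{equation}\label{eq:cotype}
\sum_k\E\|M_{k+1}-M_k\|^q\le\mathfrak m^q\sup_k\E\|M_k\|^q .
\end{equation}
Every uniformly convex space has this property for some $q$ \cite{Pi75}, and subspaces of $L_q$ have it with $\mathfrak m=2$.

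\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following hold for every $0<\eps<1$.
\begin{enumerate}
\item[(a)] For all $X$ and $Y$,
\[
\dXY(\eps)\ge\exp\big(-(C/\eps)^{n+3}\big).
\]
\item[(b)] There is $c(\eps)>0$ such that, for every large $n$, some $X$ and $Y$ satisfy
\[
\dXY(\eps)\le\exp\big(-e^{c(\eps)n}\big).
\]
\item[(c)] If $Y$ satisfies \eqref{eq:cotype}, then for all $X$,
\[
\dXY(\eps)\ge\exp\big(-(2\mathfrak m n/\eps)^{Cq}\big).
\]
\item[(d)] If $q\ge8000$, then for every large $n$ there are $X$ and a subspace $Y$ of $L_q$ with
\[
\dXY(\eps)\le\exp\big(-n^{q/5000}\big).
\]
\end{enumerate}
\end{theorem}

Let $\delta_n(\eps)$ be the infimum of $\dXY(\eps)$ over all $X$ of dimension $n$ and all $Y$. Parts (a) and (b) say that $\log\log(1/\delta_n(\eps))$ is of order exactly $n$, for every fixed $\eps\in(0,1)$. Theorem \ref{thm:Bo} bounds this quantity by $Cn\log n$, and the example in \cite{GNS12} bounds it from below by about $\log\log n$. Thus Bourgain's estimate can be improved, but its doubly exponential character cannot be removed. Part (d) shows that the polynomial bound for $L_q$ does not pass to subspaces.

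\begin{remark}
Theorem \ref{thm:main} determines the dependence on the dimension. It does not determine the joint dependence on $n$ and $\eps$ as $\eps\to0$. In (b) and (d) the space $Y$ depends on $n$, and the numerical constants have not been optimized.
\end{remark}

Our proof of (a) and (c) resembles a device of Chen, Martell and Prisuelos-Arribas \cite{CMP}. To estimate a maximal function of the gradient of the Poisson semigroup of an elliptic operator $\mathcal L$, they pass to the heat semigroup. They measure the change of its gradient between scales with the inhomogeneous vertical square function
\begin{equation}\label{eq:CMP}
\Big(\int_0^\infty\big|t\,\partial_t\nabla e^{-t^2\mathcal L}F\big|^2\,\frac{dt}{t}\Big)^{1/2},
\end{equation}
which they control by $\nabla F$ (see \cite{CD03} for the Laplace--Beltrami operator). Bourgain's proof also concerns the gradient of a Poisson semigroup, applied to a Lipschitz map $F:X\to Y$, and we work with the heat semigroup instead.

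Sample $\nabla e^{t^2\Delta}F$ at geometrically decreasing scales along a Brownian path. This gives a martingale $T_0,\dots,T_L$ of operators from $X$ to $Y$, bounded by the Lipschitz constant of $F$. Estimates for the $Y$-valued analogue of \eqref{eq:CMP} require martingale cotype. They were proved, and applied to quantitative differentiation, by Hyt\"onen and Naor \cite{HN19}. Part (c) is a short consequence of the discrete form of such an estimate, and is included mainly for comparison with (d).

For a general target we take norms before taking differences. Given $a\in X$ and stopping times $\tau_0\le\tau_1\le\dots\le L$, set
\[
\mathrm G_\tau(a):=\Big(\sum_{s\ge0}\big(\|T_{\tau_{s+1}}a\|-\|T_{\tau_s}a\|\big)^2\Big)^{1/2}.
\]
As in \cite{CMP}, this square function is bounded in terms of the gradient, and in turn it controls a maximal function. Here the maximal function is that of the probability densities
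\begin{equation}\label{eq:mu}
\mu_k(a):=e^{-n\|T_ka\|}\Big/\int_{B_X}e^{-n\|T_kx\|}\,dx,\qquad a\in B_X .
\end{equation}

\begin{theorem}\label{thm:G}
Let $D\ge1$ and let $(T_k,\F_k)_{k=0}^L$ be a martingale with values in a finite dimensional space of operators from $X$ to $Y$, with $\|T_k\|\le D$. Then, for all $a$ and $\tau$,
\begin{equation}\label{eq:G}
\E\big[\mathrm G_\tau(a)^2\,\big|\,\F_{\tau_0}\big]\le D^2\|a\|^2 .
\end{equation}
Moreover, with probability at least $3/4$,
\begin{equation}\label{eq:max}
\int_{B_X}\max_{0\le k\le L}\mu_k(a)\,da\le\exp\big(C\sqrt n\,\log^2(2nD)\big),
\end{equation}
where $C$ is an absolute constant.
\end{theorem}

Estimate \eqref{eq:max} is the source of the gain over Theorem \ref{thm:Bo}. The directions that $T_k$ contracts too much may fill only a fraction $(\eps/D)^n$ of $B_X$, and $D$ can be a power of $n$. However, they always have $\mu_k$-measure at least $(c\eps)^n$, and by \eqref{eq:max} a single measure of mass $e^{o(n)}$ dominates all the $\mu_k$.

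The examples are built so that the gradient changes at each of $e^{cn}$ scales, the change being detected in different directions at different scales. Each change repairs one defect and creates another at the next scale. Passing a defect from one summand to the next as the scale varies is reminiscent of Ribe's construction in \cite{Ri84}. Linear embeddings are excluded by a random choice of the norms, in the tradition of Gluskin \cite{Gl81} and Szarek \cite{Sz83}.

Section \ref{sec:prelim} gathers the auxiliary material. Theorem \ref{thm:G} is proved in Section \ref{sec:G}, and Theorem \ref{thm:main} in Section \ref{sec:main}.

\section{Preliminaries and auxiliary results}\label{sec:prelim}

The letter $C$ denotes absolute constants. The symbol $|\cdot|$ stands for a Hilbert space norm, a volume or a cardinality. We write $[m]=\{1,\dots,m\}$ and $\E_k=\E[\,\cdot\,|\F_k]$, and $g$ is always a standard Gaussian vector. For $\gamma\le1$, a $\gamma$-net of $B_X$ has at most $(3/\gamma)^n$ points.

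We use two classical inequalities. By Hoeffding's inequality, a sum of $N$ independent $[0,1]$-valued variables exceeds its mean by $u$ with probability at most $e^{-2u^2/N}$, and the same bound holds for the lower tail. By the Pr\'ekopa--Leindler inequality \cite{Ga02}, if $0<t<1$ and nonnegative measurable functions on $\R^n$ satisfy $h((1-t)y+tx)\ge h_0(y)^{1-t}h_1(x)^t$ for all $x,y$, then $\int h\ge(\int h_0)^{1-t}(\int h_1)^t$. In particular, marginals of log-concave functions are log-concave.

The first lemma is the annealing estimate of Lov\'asz and Vempala.

\begin{lemma}[\cite{LV06}]\label{lem:anneal}
Let $\Phi$ be a bounded convex function on $B_X$, and let $\mu^\beta$ be the probability measure on $B_X$ with density proportional to $e^{-\beta\Phi}$. If $\kappa=(2n)^{-1/2}$, then $\mu^{\beta}(E)^2\le2\mu^{(1-\kappa)\beta}(E)$ for every $\beta>0$ and every measurable $E$.
\end{lemma}

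\begin{proof}
Put $Z(\beta)=\int_{B_X}e^{-\beta\Phi}$. The function $(x,\beta)\mapsto\beta\Phi(x/\beta)$ is convex, so $\beta^nZ(\beta)=\int_{\beta B_X}e^{-\beta\Phi(x/\beta)}dx$ is log-concave. Hence
\[
Z((1-\kappa)\beta)\,Z((1+\kappa)\beta)\le(1-\kappa^2)^{-n}Z(\beta)^2\le2Z(\beta)^2 .
\]
Combine this with $(\int_Ee^{-\beta\Phi})^2\le Z((1+\kappa)\beta)\int_Ee^{-(1-\kappa)\beta\Phi}$.
\end{proof}

Next is Bourgain's almost extension theorem, with Begun's proof.

\begin{lemma}[\cite{Bo87,Be99}]\label{lem:ext}
Let $f$ satisfy \eqref{eq:dist} on a $\delta$-net, let $\delta\le r\le1/4$, and put $D'=D(1+n\delta/r)$. There is a $2D'$-Lipschitz map $F$ from $X$ to a finite dimensional subspace of $Y$ such that
\[
\|x-y\|-8Dr\le\|F(x)-F(y)\|\le D'\|x-y\|,\qquad x,y\in\tfrac12B_X .
\]
\end{lemma}

\begin{proof}
Extend $f$ to $B_X$ by composing with a Borel nearest point map onto the net. Then
\[
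\|x-y\|-2\delta\le\|f(x)-f(y)\|\le D(\|x-y\|+2\delta).
\]
For $x\in\frac12B_X$ let $F(x)$ be the average of $f$ over $x+rB_X$. We have $\|F(x)-f(x)\|\le3Dr$, which gives the lower bound.

Let $x,x+sa\in\frac12B_X$ with $\|a\|=1$ and $s>0$. Slice $rB_X$ into chords $[y,y+\ell a]$. Before normalization, such a chord contributes to $F(x+sa)-F(x)$ the vector
\[
\int_0^s\big(f(x+y+(\ell+u)a)-f(x+y+ua)\big)\,du,
\]
whose norm is at most $sD(\ell+2\delta)$. The length $\ell$ is a concave function on the projection of $rB_X$ along $a$, with maximum $2r$, so its mean is at least $2r/n$. Integrating over the chords gives the upper bound. Finally, compose $F$ with the radial retraction onto $\frac12B_X$, which is $2$-Lipschitz.
\end{proof}

The following is a form of the classical energy inequality for increasing processes.

\begin{lemma}\label{lem:count}
For each $a$ in a finite set $\Acal$, let $(Z_k^a)_k$ be a finite, nonnegative, adapted sequence with $\E_k\sum_{l\ge k}Z^a_l\le A$ for all $k$. With probability at least $3/4$,
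\[
\max_{a\in\Acal}\sum_kZ_k^a\le2A\log(8|\Acal|).
\]
\end{lemma}

\begin{proof}
Successive conditioning gives
\[
\E\Big(\sum_kZ^a_k\Big)^p\le p!\sum_{k_1\le\dots\le k_p}\E\,Z^a_{k_1}\cdots Z^a_{k_p}\le p!\,A^p .
\]
So $\E\exp(\frac1{2A}\sum_kZ_k^a)\le2$. Apply Markov's inequality and sum over $a$.
\end{proof}

The remaining three lemmas are used only for the examples.

\begin{lemma}\label{lem:exp}
For every large $m$ there are permutations $\pi_1,\dots,\pi_{100}$ of $[m]$ with the following properties. If $(\Pi_\nu v)(j)=v(\pi_\nu j)$, then $\Gamma=\sum_\nu\Pi_\nu$ is a symmetric matrix with entries in $\{0,1\}$. If $A,B\subset[m]$ have at least $m/2$ elements each, then $|\{j\in B:\pi_\nu j\in A\}|\ge m/8$ for some $\nu$.
\end{lemma}

\begin{proof}
By Friedman's theorem \cite{Fr08}, for every large $m$ there is a simple $100$-regular graph on $[m]$ whose adjacency matrix $\Gamma$ has norm at most $2\sqrt{99}+1<25$ on the vectors of mean zero. By K\"onig's theorem, $\Gamma$ is a sum of $100$ permutation matrices. With $u=\sqrt{|A||B|}\ge m/2$, we get $\langle\one_B,\Gamma\one_A\rangle\ge100u^2/m-25u\ge100m/8$.
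\end{proof}

\begin{lemma}\label{lem:gauss}
Let $B_1,\dots,B_N$ be linear maps from $\R^m$ to a Hilbert space, with $\|B_i\|\le b$ and $\|B_i\|_{\HS}^2\le H$. Then $\E\max_i|B_ig|^2\le2H+4b^2\log N$.
\end{lemma}

\begin{proof}
If $s_j$ are the singular values of $B_i$, then
\[
\E\exp\Big(\frac{|B_ig|^2}{4b^2}\Big)=\prod_j\Big(1-\frac{s_j^2}{2b^2}\Big)^{-1/2}\le\exp\Big(\frac H{2b^2}\Big).
\]
Sum over $i$ and use Jensen's inequality.
\end{proof}

We regard elements of $(\R^d)^m$ as functions on $[m]$, and $P_S$ denotes multiplication by $\one_S$. The last lemma provides exponentially many families of subsets of $[m]$. On vectors supported in the sets of one family, an arbitrary linear map is seen only through its diagonal, and only by that family.

\begin{lemma}\label{lem:sets}
Let $0<\sigma\le1/100$ and $m\ge\sigma^{-16}$. Let $I$ be a nonempty set with $|I|\le\exp(\sigma^8m)$, and put $N=m^3|I|$, so that $\log(N|I|)\le5\sigma^8m$. There are sets $S_{i,s}\subset[m]$, for $i\in I$ and $s\in[N]$, such that the following hold with $P_{i,s}=P_{S_{i,s}}$.
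\begin{enumerate}
\item[(i)] $|S_{i,s}|\le2\sigma m$, and $\theta_{i,j}:=\frac1N|\{s:j\in S_{i,s}\}|$ lies in $[\sigma/2,2\sigma]$ for all $i,j$.
\item[(ii)] Let $B_i:\R^m\to(\R^5)^m$, $i\in I$, be any linear maps with $\|B_i\|\le b$ and $\|P_{i,s}B_i\|_{\HS}^2\le H$ for all $i,s$. Then, for every $i\in I$,
\[
\frac1N\sum_s\E\max_{i',s'}|P_{i',s'}B_{i'}P_{i,s}g|^2
\le\sum_j\theta_{i,j}|(B_ie_j)(j)|^2+6\sigma H+\sigma^3b^2m .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put each $j$ in each $S_{i,s}$ independently with probability $\sigma$. We require (i), and also that for each $i$ any two distinct points lie together in $S_{i,s}$ for at most $2\sigma^2N$ values of $s$. By Hoeffding's inequality, this fails with probability at most
\[
N|I|e^{-2\sigma^2m}+2m^2|I|e^{-2\sigma^4N}<\tfrac12 .
\]

Let $\mathcal M$ be the set of nonnegative $m\times m$ matrices with entries in $m^{-2}\mathbb Z$ and column sums at most $1$. Write $\alpha(S',S)$ for the sum of the entries of $\alpha$ over $S'\times S$. Call $\omega\in I\times[N]$ \emph{bad} for $\alpha\in\mathcal M$ if there is a \emph{witness} $\omega'\ne\omega$ with
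\begin{equation}\label{eq:bad}
\alpha(S_{\omega'},S_\omega)>\sigma\,\alpha(S_{\omega'},[m])+\sigma^3m/4 .
\end{equation}
Suppose that some $\alpha$ has $4m^2$ bad indices, and fix a witness for each. In a uniformly random red--blue colouring of all indices, a bad index is red with a blue witness with probability $1/4$. So there is a set $Z$ of $m^2$ bad indices whose witnesses lie outside $Z$.

Fix $\alpha$, $Z$ and the witnesses, and condition on the sets indexed outside $Z$. The $m^2$ events \eqref{eq:bad} become independent, and by Hoeffding's inequality each has probability at most $e^{-\sigma^6m/8}$. The number of choices of $\alpha$, $Z$ and the witnesses is at most
\[
(m^2+1)^{m^2}(N|I|)^{2m^2}\le e^{13\sigma^8m^3}.
\]
The total probability is therefore less than $1/2$. Fix sets which meet the first requirements and for which no $\alpha\in\mathcal M$ has $4m^2$ bad indices.

To prove (ii) we may assume $b=1$. The term $(i',s')=(i,s)$ contributes
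\[
\frac1N\sum_s\|P_{i,s}B_iP_{i,s}\|_{\HS}^2\le\sum_j\theta_{i,j}|(B_ie_j)(j)|^2+2\sigma^2\|B_i\|_{\HS}^2 .
\]
The last summand is at most $4\sigma H$, because $\frac\sigma2\|B_i\|_{\HS}^2\le\frac1N\sum_s\|P_{i,s}B_i\|_{\HS}^2\le H$.

For the other terms, round the matrix $(|(B_{i'}e_j)(j')|^2)_{j',j}$ down to $\alpha_{i'}\in\mathcal M$. At most $4m^2|I|=4N/m$ values of $s$ make $(i,s)$ bad for some $\alpha_{i'}$. Since $\E|g|^2=m$, they contribute at most $4$ to the average. For any other $s$ and all $(i',s')\ne(i,s)$,
\[
\|P_{i',s'}B_{i'}P_{i,s}\|_{\HS}^2\le\sigma H+\sigma^3m/4+1 .
\]
By Lemma \ref{lem:gauss}, the terms with $(i',s')\ne(i,s)$ thus contribute at most
\[
2\sigma H+\sigma^3m/2+2+20\sigma^8m+4\le2\sigma H+\sigma^3m .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:G}}\label{sec:G}

Write $N_k(a)=\|T_ka\|$, which is a nonnegative submartingale. By optional stopping,
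\[
\E\big[(N_{\tau_{s+1}}(a)-N_{\tau_s}(a))^2\,\big|\,\F_{\tau_s}\big]
\le\E\big[N_{\tau_{s+1}}(a)^2\,\big|\,\F_{\tau_s}\big]-N_{\tau_s}(a)^2 .
\]
Summing over $s$ gives \eqref{eq:G}.

To obtain \eqref{eq:max}, put $M=2nD$ and $\Phi_k=nN_k$. These are convex functions from $B_X$ to $[0,M]$. We first show that they oscillate rarely, by the stopping time argument familiar from \cite{Le76}. The rest of the proof is deterministic.

\begin{claim}\label{claim:jumps}
There is $J\le M^C$ such that, with probability at least $3/4$, the following holds for all $a\in B_X$. If $k_1<l_1\le k_2<l_2\le\dots\le k_p<l_p$ and $|\Phi_{k_s}(a)-\Phi_{l_s}(a)|>1/M$ for every $s$, then $p\le J$.
\end{claim}

\begin{proof}
Let $\gamma=1/(4nM)$ and let $\Acal$ be a $(\gamma/D)$-net. For $a'\in\Acal$ put $\tau_0=0$, and let $\tau_{s+1}$ be the first $k>\tau_s$ with $|N_k(a')-N_{\tau_s}(a')|\ge\gamma$, or $\infty$ if there is none. Let $Z_k^{a'}$ be the indicator that $k\in\{\tau_1,\tau_2,\dots\}$. Apply \eqref{eq:G} to those of these times which are at least $k$, truncated at $L$. This gives $\E_k\sum_{l\ge k}Z^{a'}_l\le1+D^2/\gamma^2$. By Lemma \ref{lem:count}, with probability at least $3/4$,
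\[
\max_{a'\in\Acal}\sum_kZ_k^{a'}\le J:=2(1+D^2/\gamma^2)\log(8|\Acal|)\le M^C .
\]
Given $a$, take $a'\in\Acal$ within distance $\gamma/D$. If $k<l$ and $|\Phi_k(a)-\Phi_l(a)|>1/M$, then $|N_k(a')-N_l(a')|>2\gamma$. So $(k,l]$ contains one of the $\tau_s$, and the claim follows.
\end{proof}

Fix an outcome for which the conclusion of Claim \ref{claim:jumps} holds. For $0<\beta\le1$ let $\mu_k^\beta$ be the probability density on $B_X$ proportional to $e^{-\beta\Phi_k}$; we use the same symbol for the measure. Put $C_0=4e^6$, and call an interval $I\subset\{0,\dots,L\}$ \emph{$\beta$-stable} if $\int_{B_X}\max_{k\in I}\mu^\beta_k\le C_0$.

\begin{claim}\label{claim:env}
Let $I$ be an interval with first element $l$, and set
\[
E(I):=\Big\{a\in B_X:\max_{k\in I}|\Phi_k(a)-\Phi_l(a)|>1/M\Big\}.
\]
If $\mu_l^\beta(E(I))\le1/M$, then $I$ is $\beta$-stable.
\end{claim}

\begin{proof}
Write $E=E(I)$, $t=1/M\le1/2$ and $\Psi=\min_{k\in I}\Phi_k$. Let $x\in B_X$, $y\in B_X\setminus E$ and $z=(1-t)y+tx$. Choose $k\in I$ with $\Phi_k(x)=\Psi(x)$. If $z\notin E$, the convexity of $\Phi_k$ gives
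\[
\Phi_l(z)\le\Phi_k(z)+t\le(1-t)\Phi_l(y)+t\Psi(x)+2t .
\]
If $z\in E$, the convexity of $\Phi_l$ and the bounds $\Phi_l\le M$, $\Psi\ge0$ give
\[
\Phi_l(z)\le(1-t)\Phi_l(y)+t\Psi(x)+1 .
\]
The Pr\'ekopa--Leindler inequality therefore applies to
\[
h=e^{-\beta\Phi_l}\big(e^{2t}\one_{B_X\setminus E}+e\one_E\big),\qquad
h_0=e^{-\beta\Phi_l}\one_{B_X\setminus E},\qquad
h_1=e^{-\beta\Psi}\one_{B_X}.
\]
With $Z=\int_{B_X}e^{-\beta\Phi_l}$, it yields
\[
(e^{2t}+et)Z\ge\big((1-t)Z\big)^{1-t}\Big(\int h_1\Big)^t .
\]
Since $e^{2t}+et\le e^{5t}$ and $(1-t)^{1-t}\ge e^{-t}$, we get $\int h_1\le e^6Z$. For $k\in I$ we also have $\int_{B_X}e^{-\beta\Phi_k}\ge e^{-t}(1-t)Z\ge Z/4$. Hence $\mu_k^\beta\le4h_1/Z$ for all $k\in I$.
\end{proof}

Let $\kappa=(2n)^{-1/2}$ and $\beta\le1$, and let $I$ be $(1-\kappa)\beta$-stable. We split $I$ into $\beta$-stable intervals. Put $l_0=\min I$, and let $l_{s+1}$ be the first $l>l_s$ in $I$, if there is one, with $\mu^\beta_{l_s}(E([l_s,l]))>1/M$. Suppose that this defines $l_0,\dots,l_p$. By Claim \ref{claim:env}, the intervals $[l_s,l_{s+1})$ and $[l_p,\max I]$ are $\beta$-stable.

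For $s<p$ put $E_s=E([l_s,l_{s+1}])$. Claim \ref{claim:jumps} gives $\sum_s\one_{E_s}\le J$. By Lemma \ref{lem:anneal},
\[
\frac p{2M^2}\le\sum_{s<p}\mu_{l_s}^{(1-\kappa)\beta}(E_s)
\le J\int_{B_X}\max_{k\in I}\mu_k^{(1-\kappa)\beta}\le C_0J .
\]
Thus $I$ is a union of at most $1+2C_0JM^2$ intervals which are $\beta$-stable.

If $\beta\le1/M$, then $\mu_k^\beta\le e/|B_X|$, so $\{0,\dots,L\}$ is $\beta$-stable. Start from $\beta=(1-\kappa)^j$ with $j=\lceil\sqrt{2n}\log M\rceil$, and split $j$ times. We conclude that
\[
\int_{B_X}\max_k\mu_k\le C_0(1+2C_0JM^2)^j\le\exp(C\sqrt n\log^2M),
\]
which is \eqref{eq:max}.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The theorem follows from two propositions, proved in Sections \ref{sec:pos} and \ref{sec:neg}.

\begin{proposition}\label{prop:pos}
Let $\delta$ be at most the right-hand side in Theorem \ref{thm:main}(a) or, if $Y$ satisfies \eqref{eq:cotype}, in Theorem \ref{thm:main}(c). If a $\delta$-net embeds in $Y$ with distortion at most $D$, then $X$ embeds linearly in $Y$ with distortion at most $D/(1-\eps)$.
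\end{proposition}

\begin{proposition}\label{prop:neg}
There is an absolute constant $\lambda_0\ge1000$ with the following property. Let $\lambda\ge\lambda_0$, and let $n$ and $L$ be integers with $n\ge\lambda^{400}$ and $1\le L\le\exp(\lambda^{-200}n)$. Then there are $X$ of dimension $n$ and $Y$ such that:
\begin{enumerate}
\item[(i)] every $n2^{-L}$-separated subset of $B_X$ embeds in $Y$ with distortion at most $10\lambda$;
\item[(ii)] $X$ does not embed linearly in $Y$ with distortion at most $\lambda^2/256$;
\item[(iii)] the norm of $Y$ is the maximum of at most $n^4L^2$ Hilbertian seminorms.
\end{enumerate}
\end{proposition}

Parts (a) and (c) of the theorem are immediate from Proposition \ref{prop:pos}. Letting $\eps\to0$ in it, we also recover the fact \cite{HM82} that $c_Y(X)$ can be computed with linear embeddings. So (ii) gives $c_Y(X)\ge\lambda^2/256$.

For (b), take $\lambda=\max\{\lambda_0,3000/(1-\eps)\}$ and $L=\lfloor\exp(\lambda^{-200}n)\rfloor$. Every $\delta$-net $\Ncal$ with $\delta\ge n2^{-L}$ has $c_Y(\Ncal)\le10\lambda<(1-\eps)c_Y(X)$. Hence $\dXY(\eps)\le n2^{-L}$, which gives (b) with $c(\eps)=\lambda^{-200}/2$.

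For (d), take $\lambda=n^{1/400}$ and $L=\lfloor n^{q/4000}\rfloor$, which is admissible for large $n$. Replace the maximum in (iii) by the $\ell_q$-norm. The resulting space $Y_q$ is isometric to a subspace of $\ell_q(\ell_2)$, hence of $L_q$. The norm changes by a factor of at most $(n^4L^2)^{1/q}\le n^{1/1000}$. For the same nets,
\[
\frac{c_{Y_q}(\Ncal)}{c_{Y_q}(X)}\le\frac{2560\,n^{1/500}}{\lambda}=2560\,n^{-1/2000}.
\]
For large $n$ this is less than $1-\eps$, and $n2^{-L}\le\exp(-n^{q/5000})$. This proves (d).

\subsection{Proof of Proposition \ref{prop:pos}}\label{sec:pos}

By John's theorem, any two $n$-dimensional normed spaces are isomorphic with distortion at most $n$, so we may assume $D\le n$. By the same theorem we identify $X$ with $\R^n$ so that $\|x\|\le|x|\le\sqrt n\|x\|$. Put $\rho=(\eps/(20n))^4$. We suppose that the conclusion fails and that $\delta\le\rho^{L+3}$ for an integer $L\ge1$, and we bound $L$.

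\medskip
\noindent\textbf{Step 1:} \emph{the martingale.}
Apply Lemma \ref{lem:ext} with $r=n\rho^{L+2}$. We obtain a map $F$, with Lipschitz constant at most $2D(1+\rho)\le4n$, such that
\begin{equation}\label{eq:F}
\|x-y\|-\rho^{L+1}\le\|F(x)-F(y)\|\le D(1+\rho)\|x-y\|,\qquad x,y\in\tfrac12B_X .
\end{equation}
Let $g_1,\dots,g_{L+1}$ be independent standard Gaussian vectors, let $\F_k$ be generated by $g_1,\dots,g_k$, and put $x_k=\sum_{l=1}^k\rho^lg_l$. For $0\le k\le L$ define
\[
F_k(x)=\E F(x+x_{L+1}-x_k),\qquad T_k=\nabla F_k(x_k)=\E_k\nabla F(x_{L+1}).
\]
Thus $F_k=e^{t_k^2\Delta}F$ with $2t_k^2=\sum_{l=k+1}^{L+1}\rho^{2l}$, and $(T_k)$ is a martingale with $\|T_k\|\le4n$.

Note that $\E\sum_{l>k}\rho^l\|g_l\|\le2\sqrt n\rho^{k+1}$. So the events $\Omega_k=\{\|x_k\|\le1/8\}$ hold simultaneously with probability at least $1-16\sqrt n\rho\ge3/4$. On $\Omega_k$, the conditional probability that $x_{k+1}$ or $x_{L+1}$ lies outside $\frac14B_X$ is at most $16\sqrt n\rho$. Hence
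\begin{equation}\label{eq:up}
\|T_k\|\le D(1+\rho)(1+16\sqrt n\rho)\le(1+\eps/10)D\qquad\text{on }\Omega_k .
\end{equation}

Let $k<L$, $\|a\|=1$ and $s=\rho^{k+3/2}$. For $0\le u\le s$, the densities of $\rho^{k+1}g$ and $\rho^{k+1}g+ua$ differ in $L^1$ by at most $|ua|/\rho^{k+1}\le\sqrt{n\rho}$. Averaging over $u$, we get
\[
\E_k\|T_{k+1}a\|\ge\frac1s\,\E_k\|F_{k+1}(x_{k+1}+sa)-F_{k+1}(x_{k+1})\|-4n\sqrt{n\rho}.
\]
Moreover $\sup\|F_{k+1}-F\|\le8n\sqrt{n\rho}\,s$ and $\rho^{L+1}\le\sqrt\rho\,s$. On $\Omega_k$, \eqref{eq:F} now gives
\[
\E_k\|T_{k+1}a\|\ge(1-\sqrt\rho)(1-16\sqrt n\rho)-20n\sqrt{n\rho}\ge1-\eps/10 .
\]
Here $\E_k$ is an integral in $g_{k+1}$, so the estimate holds for all unit vectors $a$ at once. Define the defect $d_k(a)=(1-\eps/10)\|a\|-\|T_ka\|$. We have shown that
\begin{equation}\label{eq:defect}
d_k(a)\le\E_k\big(\|T_{k+1}a\|-\|T_ka\|\big)\qquad\text{on }\Omega_k,\quad k<L,\quad a\in X .
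\end{equation}

If $\|T_ka\|\ge(1-\eps/2)\|a\|$ held for all $a$ at some point of $\Omega_k$, then by \eqref{eq:up} the operator $T_k$ would have distortion at most $D/(1-\eps)$. So at every point of $\Omega_k$ there is $a_k$ with
\begin{equation}\label{eq:ak}
\|a_k\|=1,\qquad d_k(a_k)>2\eps/5 .
\end{equation}

\medskip
\noindent\textbf{Step 2:} \emph{targets with martingale cotype.}
By \eqref{eq:defect} and \eqref{eq:ak}, we have $\E_k\|T_{k+1}-T_k\|\ge2\eps/5$ on $\Omega_k$. If $(v_i)$ is an Auerbach basis of $X$, then $\|T\|\le\sum_i\|Tv_i\|$ for every operator $T$. Applying \eqref{eq:cotype} to the martingales $(T_kv_i)_k$, we obtain
\[
\tfrac34L\,(2\eps/5)^q\le\sum_{k<L}\E\|T_{k+1}-T_k\|^q\le(4n^2\mathfrak m)^q .
\]
This is false for $L=\lceil2(10n^2\mathfrak m/\eps)^q\rceil$. For that $L$ and a large $C$, the number $\rho^{L+3}$ exceeds the bound in (c). This settles that case.

\medskip
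\noindent\textbf{Step 3:} \emph{arbitrary targets.}
Let $\Acal$ be an $\eps/(100n)$-net. For $a\in\Acal$ and $k<L$, let $Z_k^a$ be the indicator of $\Omega_k\cap\{d_k(a)\ge\eps/20\}$. By \eqref{eq:defect},
\[
Z_k^a\le400\,\eps^{-2}\,\E_k\big(\|T_{k+1}a\|-\|T_ka\|\big)^2 .
\]
By \eqref{eq:G}, Lemma \ref{lem:count} applies with $A=6400n^2\eps^{-2}$. Its conclusion, estimate \eqref{eq:max}, and the event $\bigcap_k\Omega_k$ each have probability at least $3/4$. Fix an outcome for which all three hold. Since $d_k$ is $5n$-Lipschitz, the sets $E_k=\{a\in B_X:d_k(a)\ge\eps/10\}$ satisfy
\begin{equation}\label{eq:overlap}
\sum_{k<L}\one_{E_k}\le Cn^3\eps^{-2}\log(2n/\eps).
\end{equation}

Let $W_k=\{a\in B_X:\|T_ka\|\le1\}$. By \eqref{eq:ak}, $E_k$ contains $\frac12a_k+\frac\eps{20}W_k$, and clearly $\|T_ka\|\le1$ on $E_k$. The norm with unit ball $W_k$ is at most $1+\|T_ka\|$ on $B_X$. Hence
\[
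\int_{B_X}e^{-n\|T_ka\|}\,da\le e^n\,n!\,n^{-n}|W_k|\le e^n|W_k| .
\]
It follows that $\mu_k(E_k)\ge e^{-2n}(\eps/20)^n$. Summing over $k$, and using \eqref{eq:overlap} and \eqref{eq:max}, we get
\[
L\,e^{-2n}(\eps/20)^n\le Cn^3\eps^{-2}\log(2n/\eps)\exp\big(C\sqrt n\log^2(8n^2)\big).
\]
Thus $L\le C^n\eps^{-n-2}\log(2/\eps)$. For the first integer $L$ that violates this bound, $\rho^{L+3}$ exceeds the bound in (a) if the constant there is large enough. The proposition follows.\qed

\subsection{Proof of Proposition \ref{prop:neg}}\label{sec:neg}

Put
\[
m=\lfloor n/2\rfloor,\qquad\Lambda=\lambda^8,\qquad\sigma=\lambda^{-21}.
\]
Take $\lambda_0$ so large that Lemma \ref{lem:exp} applies, and let $\pi_\nu$, $\Pi_\nu$ and $\Gamma$ be as in that lemma. Let $\mathcal T$ be a maximal $\lambda^{-5}$-separated subset of the disc $\{t\in\R^2:|t|\le1/4\}$, so that $|\mathcal T|\le\lambda^{10}$.

\medskip
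\noindent\textbf{Step 1:} \emph{the spaces.}
Write $\R^n=\R^m\times\R^m\times\R^{n-2m}\subset\ell_2$. For $k\in\mathbb Z$, let $U_k$ be the inclusion of $\R^m$ as the first factor if $k$ is even and as the second if $k$ is odd. In this subsection $x_k$ denotes $U_k^*x$, for $x\in\ell_2$. Define linear maps on $\R^n$ by
\begin{align*}
\xi_k(x)&=x_k+\lambda\Gamma x_{k+1}\in\R^m,\\
\zeta_{k,\nu}(x)&=\big(\Pi_\nu\xi_{k-1}(x)-\lambda x_k,\ \xi_k(x)-x_k\big)\in(\R^2)^m .
\end{align*}
Put $V_{k,\nu}=\lambda U_k-U_{k+1}\Pi_\nu$. Since $\Gamma$ has entry $1$ at $(\pi_\nu j,j)$, for every $j$ we have
\begin{equation}\label{eq:zero}
\zeta_{k,\nu}(U_ke_j)(j)=0,\qquad\xi_k(V_{k,\nu}e_j)(j)=0 .
\end{equation}

The space $Y$ consists of the tuples
\[
y=\big(h,\ (p_k)_{0\le k<L},\ (w_k)_{0\le k<L},\ (z_{k,\nu})_{0\le k\le L,\ \nu\in[100]}\big),
\]
where $h\in\ell_2$, $p_k\in\R^m$ and $w_k,z_{k,\nu}\in(\R^2)^m$. We set $w_L=0$. A \emph{test} $i$ is a pair of linear maps, $Q_i$ on $\R^n$ and $R_i$ on $Y$, from the following list, where $\nu\in[100]$ and $t\in\mathcal T$:
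\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
\text{test}&\text{range}&Q_ix&R_iy\\ \hline
\mathrm I_k&0\le k<L&\xi_k(x)&(p_k,w_k)\\
\mathrm{II}_{k,\nu}&0\le k\le L&\zeta_{k,\nu}(x)&z_{k,\nu}\\
\mathrm{III}&k=0,\ \nu=1&(x_0,\zeta_{0,1}(x))&(w_0,z_{0,1})\\
\mathrm{IV}_{k,\nu,t}&1\le k\le L&(x_k,\zeta_{k,\nu}(x))&(h_k+t\cdot\Pi_\nu w_{k-1},\ w_k,\ z_{k,\nu})
\end{array}
\]
Different labels count as different tests, even when some of the maps coincide. We view all values as elements of $(\R^5)^m$. Note that $\|Q_i\|\le2+201\lambda\le\lambda^2$ for the Euclidean norms.

The set $I$ of tests has at most $\lambda^{11}L\le\exp(\sigma^8m)$ elements, and $m\ge\sigma^{-16}$. Take the sets of Lemma \ref{lem:sets}, and define $X=(\R^n,\|\cdot\|_X)$ and the norm of $Y$ by
\[
\|x\|_X=\max\Big\{|x|,\ \Lambda\max_{i,s}|P_{i,s}Q_ix|\Big\},\qquad
\|y\|_Y=\max\Big\{\lambda|h|,\ \Lambda\max_{i,s}|P_{i,s}R_iy|\Big\}.
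\]
By Lemma \ref{lem:sets}(i),
\begin{equation}\label{eq:crude}
\|x\|_X\le\Lambda\lambda^2|x|,\qquad\tfrac\sigma2\Lambda^2|R_iy|^2\le\|y\|_Y^2 .
\end{equation}
In particular $\|\cdot\|_Y$ is a complete norm. It is the maximum of $1+m^3|I|^2\le n^4L^2$ Hilbertian seminorms, which is (iii).

Here is the purpose of the tests. In the nonlinear embedding, $w_k$ will wind around circles of radius $2^{-k}$. Test $\mathrm{IV}_{k,\nu,t}$ then reads large increments of $x_k$ from its first component, and small ones from $w_k$. A linear map cannot tell scales apart. Test III forces it to use $w_0$. If it uses $w_{k-1}$, the first component of $\mathrm{IV}_{k,\nu,t}$ cancels for some $t$, so it must use $w_k$. This is impossible for $k=L$.

\medskip
\noindent\textbf{Step 2:} \emph{the nonlinear embedding.}
Let $\phi_k(u)=2^{-k}(\cos2^ku,\sin2^ku)$, applied coordinatewise. Define $f:X\to Y$ by
\[
h=x,\qquad p_k=\xi_k(x),\qquad w_k=\phi_k(\xi_k(x)),\qquad z_{k,\nu}=\zeta_{k,\nu}(x).
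\]
Fix $x,x'\in B_X$, a test $i$ and $j\in[m]$. Put
\[
Q=|Q_i(x-x')(j)|,\qquad R=|R_i(f(x)-f(x'))(j)| .
\]
We claim that
\begin{equation}\label{eq:window}
R\le\lambda Q,\qquad Q\le5R+2^{-L}.
\end{equation}
This is clear for tests I and II, since $\phi_k$ is $1$-Lipschitz. For tests III and IV, write $u=(x-x')_k(j)$ and $v=(v_1,v_2)=\zeta_{k,\nu}(x-x')(j)$. Then
\[
\xi_{k-1}(x-x')(\pi_\nu j)=\lambda u+v_1,\qquad\xi_k(x-x')(j)=u+v_2 .
\]
Hence $R\le|u|+\frac14|\lambda u+v_1|+|u+v_2|+|v|\le\lambda Q$.

For the second inequality, note that $|v|\le R$. If $k<L$ and $|u|\le2^{1-k}$, the increment of $w_k(j)$ has length
\[
2^{1-k}|\sin(2^{k-1}(u+v_2))|\ge|u|/2-|v_2|,
\]
so $|u|\le4R$. This covers test III, because $|u|\le|x-x'|\le2$. In test IV, the increment of $t\cdot w_{k-1}(\pi_\nu j)$ is at most $2^{-k}$ in absolute value, so $|u|\le R+2^{-k}$. This suffices if $k=L$, and gives $|u|\le2R$ if $|u|>2^{1-k}$. So \eqref{eq:window} holds in all cases.

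Taking $\ell_2$-norms over $j\in S_{i,s}$, and using $\Lambda\sqrt m\le n/2$, we obtain
\[
\|f(x)-f(x')\|_Y\le\lambda\|x-x'\|_X,\qquad
\|x-x'\|_X\le5\|f(x)-f(x')\|_Y+\tfrac12n2^{-L}.
\]
This proves (i).

\medskip
\noindent\textbf{Step 3:} \emph{the diagonal of a linear embedding.}
Put $K=\lambda^2/256$, and suppose that a linear map $T$ satisfies
\[
\|x\|_X\le\|Tx\|_Y\le K\|x\|_X,\qquad x\in X .
\]
From now on $h(x)$, $w_k(x)$ and $z_{k,\nu}(x)$ denote the components of $Tx$.

The map $P_{i,s}Q_i$ has rank at most $10\sigma m$ and norm at most $\lambda^2$. By Lemma \ref{lem:gauss},
\[
\E\|U_kg\|_X^2\le m+\Lambda^2\lambda^4(20\sigma+20\sigma^8)m\le2m .
\]
Consequently, for all $k$, $i$ and $s$,
\begin{equation}\label{eq:HS}
\lambda^2\sum_j|h(U_ke_j)|^2\le2K^2m,\qquad\Lambda^2\|P_{i,s}R_iTU_k\|_{\HS}^2\le2K^2m .
\end{equation}
The next two claims use the upper and the lower bound for $T$, respectively, to constrain its diagonal entries.

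\begin{claim}\label{claim:small}
Let $V:\R^m\to\R^n$ have Euclidean norm at most $2\lambda$, and let $i$ be a test with $(Q_iVe_j)(j)=0$ for all $j$. Then $|(R_iTVe_j)(j)|\le1/8$ for all but at most $64\lambda^{-10}m$ values of $j$.
\end{claim}

\begin{claim}\label{claim:large}
Let $i$ be the test $\mathrm{III}$, with $k=0$, or a test $\mathrm{IV}_{k,\nu,t}$. Then $|(R_iTU_ke_j)(j)|\le1/2$ for at most $\lambda^{-12}m$ values of $j$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:small}]
Apply Lemma \ref{lem:sets}(ii) to $B_{i'}=Q_{i'}V$, with $b=2\lambda^3$ and $H=10\sigma mb^2$. The diagonal term vanishes, so
\[
\frac1N\sum_s\E\|VP_{i,s}g\|_X^2\le8\lambda^2\sigma m+61\Lambda^2\sigma^2b^2m\le9\lambda^2\sigma m .
\]
On the other hand,
\[
\frac1N\sum_s\E\|TVP_{i,s}g\|_Y^2\ge\frac{\Lambda^2}N\sum_s\|P_{i,s}R_iTVP_{i,s}\|_{\HS}^2
\ge\frac{\Lambda^2\sigma}2\sum_j|(R_iTVe_j)(j)|^2 .
\]
The last sum is therefore at most $18K^2\lambda^2\Lambda^{-2}m\le\lambda^{-10}m$. Conclude by Chebyshev's inequality.
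\end{proof}

\begin{proof}[Proof of Claim \ref{claim:large}]
Let $A$ be the set of these $j$, and put $\Theta=\sum_{j\in A}\theta_{i,j}\ge\sigma|A|/2$. Since $x_k$ is a component of $Q_ix$,
\[
\Lambda^2\Theta\le\frac1N\sum_s\E\|U_kP_AP_{i,s}g\|_X^2\le\frac1N\sum_s\E\|TU_kP_AP_{i,s}g\|_Y^2 .
\]
By \eqref{eq:HS}, the term $\lambda|h|$ of the norm contributes at most $4\sigma K^2m$ to the right-hand side. For the other term, apply Lemma \ref{lem:sets}(ii) to $B_{i'}=R_{i'}TU_kP_A$. By \eqref{eq:crude} and \eqref{eq:HS} we may take $b^2=2K^2\lambda^4/\sigma$ and $H=2K^2m/\Lambda^2$. The diagonal term is at most $\Theta/4$, by the definition of $A$. Hence
\[
\Lambda^2\Theta\le4\sigma K^2m+\tfrac14\Lambda^2\Theta+12\sigma K^2m+2\lambda^{20}\sigma^2K^2m
\le\tfrac14\Lambda^2\Theta+17\sigma K^2m .
\]
It follows that $|A|\le46K^2\Lambda^{-2}m\le\lambda^{-12}m$.
\end{proof}

\medskip
\noindent\textbf{Step 4:} \emph{the contradiction.}
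For $0\le k\le L$ put
\[
c_k(j)=w_k(U_ke_j)(j)\in\R^2,\qquad A_k=\{j:|c_k(j)|\ge1/4\}.
\]
For $k\ge1$ put also
\[
b_k(j)=\langle h(U_ke_j),U_ke_j\rangle,\qquad c'_{k,\nu}(j)=w_{k-1}(U_ke_j)(\pi_\nu j).
\]
In view of \eqref{eq:zero}, Claim \ref{claim:small} applies to $\mathrm{II}_{k,\nu}$ with $V=U_k$, and to $\mathrm I_{k-1}$ with $V=V_{k-1,\nu}$. So, for fixed $k$ and $\nu$, each of the inequalities
\begin{equation}\label{eq:rel}
|z_{k,\nu}(U_ke_j)(j)|\le\tfrac18,\qquad|\lambda c_{k-1}(\pi_\nu j)-c'_{k,\nu}(j)|\le\tfrac18
\end{equation}
fails for at most $64\lambda^{-10}m$ values of $j$. The first is available for $k\ge0$ and the second for $k\ge1$.

Suppose that $j\notin A_0$ and that the first inequality holds with $k=0$, $\nu=1$. Then the $j$th diagonal entry in test III has length at most $3/8$. By Claim \ref{claim:large},
\[
|A_0|\ge m-\lambda^{-12}m-64\lambda^{-10}m\ge m/2 .
\]
On the other hand $A_L=\emptyset$. So there is $k\ge1$ with $|A_{k-1}|\ge m/2>|A_k|$.

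By Lemma \ref{lem:exp}, there is $\nu$ such that at least $m/8$ indices $j$ satisfy $j\notin A_k$ and $\pi_\nu j\in A_{k-1}$. By \eqref{eq:HS}, at most $m/32$ indices have $|b_k(j)|>8K/\lambda=\lambda/32$. Discard these, together with those for which \eqref{eq:rel} fails. At least $m/16$ indices remain. Let $j$ be one of them.

By \eqref{eq:rel}, $|c'_{k,\nu}(j)|\ge\lambda/4-1/8\ge\lambda/8$. Since $\pi_\nu j$ belongs to one of the sets of test $\mathrm I_{k-1}$, we also have
\[
|c'_{k,\nu}(j)|\le\Lambda^{-1}\|TU_ke_j\|_Y\le K\lambda^2\le\lambda^4 .
\]
The vector $-b_k(j)c'_{k,\nu}(j)/|c'_{k,\nu}(j)|^2$ has length at most $1/4$. Choose $t\in\mathcal T$ within distance $\lambda^{-5}$ of it. Then $|b_k(j)+t\cdot c'_{k,\nu}(j)|\le1/8$. For $i=\mathrm{IV}_{k,\nu,t}$ we get
\[
|(R_iTU_ke_j)(j)|\le|b_k(j)+t\cdot c'_{k,\nu}(j)|+|c_k(j)|+|z_{k,\nu}(U_ke_j)(j)|\le\tfrac12 .
\]
By Claim \ref{claim:large}, this can happen for at most $|\mathcal T|\lambda^{-12}m\le\lambda^{-2}m<m/16$ indices $j$. This contradiction proves (ii), and completes the proofs of Proposition \ref{prop:neg} and Theorem \ref{thm:main}.\qed

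\end{document}
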